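\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=28mm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\F}{\mathscr F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\CM}{\mathrm{CM}}

\title[Openness of K-stability for slc varieties]{Openness of K-stability and moduli of polarized semi-log canonical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

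\begin{document}
\begin{abstract}
We prove that uniform K-stability, in the divisorial form of Boucksom and Jonsson, is Zariski open in every locally stable family of polarized slc pairs. The polarization is arbitrary and the fibers need not be klt. We also show that a stable slc fiber strictly minimizes the CM degree. Hence all stable polarized varieties form a separated Deligne--Mumford stack. The main new tool is a rescaling of destabilizing valuations along lc centers, which restores the compactness that is lost outside the klt case.
\end{abstract}
\maketitle

\section{Introduction}
The ground field is $\C$, and $n\ge1$ is the dimension of the polarized varieties under consideration.

\subsection{K-moduli for arbitrary polarizations}
To obtain a moduli space from a stability condition, one needs two properties.
\begin{itemize}
\item[(O)] The stable fibers of a family form a Zariski open set.
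\item[(S)] A family over a punctured curve has at most one stable limit.
\end{itemize}
Both are known for KSBA stable pairs \cite{Ko23} and for uniformly K-stable Fano varieties \cite{BL22,BX}. Odaka \cite[Conjecture 8.1]{O20} predicted that (S) holds for any polarization because a K-stable fiber minimizes the CM degree. Hattori \cite{H} proved this for cscK manifolds with discrete automorphism group and for specially K-stable pairs; see also \cite{H2}. Less is known about (O). There are analytic moduli spaces of cscK manifolds \cite{FS,DN}. Zariski openness of the cscK condition was studied under additional hypotheses in \cite{Do,ZZ}, and the condition is very general by \cite{De}.

K-semistable pairs are slc \cite{O13}, and the KSBA theory shows that nothing better can be expected. The aim of this paper is to establish (O) and (S) for all slc pairs.

\subsection{Main results}
We use the \emph{divisorial stability} of Boucksom and Jonsson \cite{BJ}, extended to slc pairs through the normalization (Definition \ref{def:st}). It implies uniform K-stability. The converse holds for manifolds by Trusiani \cite{Tr}; see \cite{FHX} for klt varieties. We neither prove nor use the converse for non-klt pairs. KSBA stable pairs, polarized klt Calabi--Yau pairs and uniformly K-stable log Fano pairs are all divisorially stable.

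A family $(X,\Delta)\to B$ over a reduced base is \emph{locally stable} if it is a flat family of slc pairs with $K_{X/B}+\Delta$ $\Q$-Cartier \cite{Ko23}. All our families are projective with connected fibers.

\begin{thm}[$=$ Theorem \ref{open}]\label{mt1}
Let $(X,\Delta)\to B$ be a locally stable family over a reduced scheme of finite type, and let $L$ be a relatively ample $\Q$-line bundle. Then the set of $b\in B$ such that $(X_b,\Delta_b,L_b)$ is divisorially stable is Zariski open.
\end{thm}

\begin{thm}[$=$ Theorem \ref{cm}]\label{mt2}
In a normal $\Q$-Gorenstein polarized family over a curve, a divisorially semistable slc fiber minimizes the CM degree. A divisorially stable slc fiber minimizes it strictly.
\end{thm}

\begin{cor}[$=$ Corollary \ref{moduli}]
Divisorially stable polarized slc varieties form a separated Deligne--Mumford stack locally of finite type. It has a separated coarse moduli space.
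\end{cor}

For manifolds with finite $\mathrm{Aut}(X,L)$, divisorial stability is equivalent to the existence of a cscK metric \cite{BJ25,Tr}. So Theorem \ref{mt1} also gives Zariski openness of the cscK condition in that case. We make no claim about properness.

\subsection{The technical heart of the proof}
Divisorial stability is an inequality $\beta(\mu)\ge\sigma\|\mu\|$ for measures $\mu$ on the space of valuations. For klt pairs, a bound on the entropy allows approximation by test configurations of bounded exponent, and these vary in bounded families. For lc pairs this fails. Let $p$ be a point of coefficient one on a curve with $\deg L=1$. Put mass $c$ at $2c^{-2}\ord_p$ and the rest at the trivial valuation. This measure has energy $1$ and entropy $0$, but it is invisible at every fixed exponent as $c\to0$. In higher dimension such a ``bubble'' carries an arbitrary filtration of an lc center, and bubbles along different centers occur at many scales at once.

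We show that a destabilizing bubble can be enlarged to a definite size. First we rewrite stability as a comparison between numbers of conditions imposed on sections of two line bundles. The same perturbation by log discrepancies appears in the work of Darvas and Zhang \cite{DZ}. A pigeonhole argument then isolates one scale for each lc center. Near a center $Z$ of codimension $k$, we split each valuation into an lc place and a valuation of $Z$. We prove that dividing the lc places by $\lambda$ multiplies both numbers of conditions by nearly $\lambda^k$, while the log discrepancies do not increase. This uses a basis adapted to many lc places at once, obtained by the method of Blum and Liu \cite{BL26}, and a Wronskian estimate. Induction on $\dim Z$ removes all bubbles.

\subsection{Structure of this paper}
In \S\ref{s2} we collect facts on filtrations and on lc places. In \S\ref{s31} we specialize filtrations to an slc fiber and prove Theorem \ref{mt2}. In \S\ref{s32} we separate scales, and in \S\ref{s33} we rescale along an lc center. Theorem \ref{mt1} is proved in \S\ref{s34}.

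\section{Preliminaries}\label{s2}
Unless otherwise stated, a valuation is of the form $c\ord_F$ with $c\in\Q_{\ge0}$. Polarizations are ample $\Q$-line bundles, and $m$ is sufficiently divisible. We write $A$ for the log discrepancy of the pair at hand.

\subsection{Filtrations and divisorial stability}
Let $(X,L)$ be a polarized variety and $\F$ a linearly bounded multiplicative filtration of its section ring. Put $f(\lambda)=\vol(\bigoplus_m\F^{m\lambda}H^0(mL))/L^n$. Let $e(\F)$ be the maximum of the support of the probability measure $-df$, let $S(\F)$ be its barycenter, and put $J(\F)=e(\F)-S(\F)$. The function $f^{1/n}$ is concave on $(-\infty,e(\F))$ \cite{BC}.

A function $\psi$, bounded below on a nonempty set of valuations, defines the filtration
\[
\F_\psi^{m\lambda}H^0(mL)=\{s\mid v(s)+m\psi(v)\ge m\lambda\text{ for all }v\}.
\]
We denote its invariants by $S_L(\psi)$ and $J_L(\psi)$. For finitely many $v_i$ we regard $\psi$ as a vector $t=(t_i)$.

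An \emph{FS function} of level $m$ is $\varphi(v)=\max_p(\lambda_p-v(s_p)/m)$, where the $s_p\in H^0(mL)$ have no common zero and $\lambda_p\in\frac1m\Z$. It corresponds to the flag ideal $\sum\tau^{-m\lambda_p}(s_p)$ on $X\times\A^1_\tau$, and $S_L(\varphi)$ is the normalized self-intersection number of the associated test configuration. Given $\F$, adapted bases of $H^0(mL)$ define FS functions $\varphi_m$ with
\begin{equation}\label{approx}
S_L(\varphi_m)\to S(\F),\qquad J_L(\varphi_m)\to J(\F),
\end{equation}
by \cite{BC}. If $\F=\F_\psi$, then $\varphi_m\le\psi$.

Let $(X,\Delta)$ be lc, let $\varphi$ be an FS function and let $\eta\ge0$. For any polarization, the filtration of $\varphi+\eta A$ is already defined by finitely many valuations. These come from the components over $\tau=0$ of a log resolution of $\Delta$ and the flag ideal.

The energy of a probability measure $\mu_\xi=\sum\xi_i\delta_{v_i}$ is Legendre dual to the concave function $S_L$, by \cite{BJ} and \eqref{approx}:
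\begin{equation}\label{leg}
\|\mu_\xi\|_L=\sup_t\,(S_L(t)-\xi\cdot t),\qquad S_L(t)=\min_\xi\,(\|\mu_\xi\|_L+\xi\cdot t).
\end{equation}
The supremum is attained if all $\xi_i>0$. The energy is homogeneous of degree one in $L$. By \cite[Theorems 2.12 and 2.15]{BJ} it is differentiable in $L$. Moreover, if $\pm\theta\le\varepsilon L$ in the nef order and $\varepsilon$ is small, then
\begin{equation}\label{holder}
\bigl|\,\|\mu\|_{L+\theta}-\|\mu\|_L-\nabla_\theta\|\mu\|_L\bigr|\le C_n\varepsilon^{1+\alpha_n}\|\mu\|_L,
\end{equation}
where $C_n,\alpha_n>0$ depend only on $n$.

\begin{de}\label{def:st}
For a polarized lc pair, put
\[
\beta(\mu)=\int A\,d\mu+\nabla_{K_X+\Delta}\|\mu\|_L,\qquad \sigma(X,\Delta,L)=\inf_{\|\mu\|_L>0}\frac{\beta(\mu)}{\|\mu\|_L}.
\]
Let $(X,\Delta,L)$ be a polarized slc pair, and let $(X_j,\Delta_j,L_j)$ be the components of its normalization, with the conductor included in $\Delta_j$. We call it \emph{divisorially stable} (resp.\ \emph{semistable}) if the slopes $(K_{X_j}+\Delta_j)\cdot L_j^{n-1}/L_j^n$ are all equal and $\sigma:=\min_j\sigma(X_j,\Delta_j,L_j)$ is positive (resp.\ nonnegative).
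\end{de}

\subsection{Deficits}
For finitely many valuations $v_i$ and real numbers $a_i$, put
\[
c_L(a)=L^n-\vol\Bigl(\bigoplus_m\{s\in H^0(mL)\mid v_i(s)\ge ma_i\ \forall i\}\Bigr),\quad
D_L(a)=\frac1{L^n}\int_0^\infty c_L(a-\lambda)\,d\lambda .
\]
We write $c_L(v,a)$ when the valuations have to be specified. If we add the trivial valuation with value $0$ to $t=-a$, then $S_L(t)=-D_L(a)$.

\begin{lem}\label{def}
\begin{enumerate}
\item $c_L(a)$ is subadditive under unions of index sets, increasing in $a$ and in $L$, and homogeneous of degree $n$ in $(L,a)$. In particular, for $r\ge1$ we have $D_L(ra)\le r^{n+1}D_L(a)$, $c_{rL}\le r^nc_L$ and $c_{L/r}\ge r^{-n}c_L$.
\item $S_{(1+r)L}(t)\ge S_L(t)+2^{-n}rJ_L(t)$ for $0\le r\le1$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The number $c_L(a)$ is an asymptotic codimension. If $L'-L$ is ample, multiplication by a general section of $m(L'-L)$ embeds the quotient space for $L$ into that for $L'$. The other assertions follow at once.

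(2) We may assume $e(\F_t)=0$, so that $J_L(t)=D_L(-t)$. If $c_L(a)<L^n$, the concavity of $\vol^{1/n}$ gives $c_L(a/2)\le(1-2^{-n})c_L(a)$, because $(\frac{1+x}2)^n\ge2^{-n}+(1-2^{-n})x^n$ on $[0,1]$. Hence $S_{2L}(t)\ge-D_{2L}(-t)\ge-(1-2^{-n})J_L(t)$. This is the case $r=1$. By \eqref{leg}, $S_{(1+r)L}(t)$ is concave in $r$.
\end{proof}

\subsection{Bases adapted to lc places}
The following is a local version of the valuative independence of Blum and Liu \cite{BL26}, and we follow their method.

\begin{prop}\label{rees}
Let $(V=\operatorname{Spec}\cA,\Delta)$ be an lc pair over a field $\kappa$ of characteristic zero, and $o$ a rational point with ideal $\fm$. Let $\nu_1,\dots,\nu_l$ be $\Z$-valued lc places centered at $o$, given by geometrically irreducible divisors. There are $y_1,\dots,y_e\in\fm$, the complement $\Gamma\subset\Z_{\ge0}^e$ of a monomial ideal, and a finite set $\Xi\subset\kappa$ with the following properties.
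\begin{enumerate}
\item Every $f\in\cA$ is a polynomial in $y$ whose monomials satisfy $\nu_j(y^\beta)\ge\nu_j(f)$ for all $j$.
\item The $y^\gamma$, $\gamma\in\Gamma$, form a topological basis of $\widehat{\cO}_{V,o}$.
\item For all $\beta$ and $N$, $y^\beta$ is a finite sum of terms $cy^\gamma$, where $\gamma\in\Gamma$ or $|\gamma|>N$, where $\nu_j(y^\gamma)\ge\nu_j(y^\beta)$ for all $j$, and where $c$ is a product of $O(|\gamma|)$ elements of $\Xi$.
\end{enumerate}
In particular $\nu_j(\sum_\Gamma c_\gamma y^\gamma)=\min_{c_\gamma\ne0}\nu_j(y^\gamma)$.
\end{prop}
\begin{proof}
For $a\in\Z^l$ put $\fa_a=\{f\mid\nu_j(f)\ge a_j\ \forall j\}$, and let $\mathcal R=\bigoplus_a\fa_a\tau^{-a}$. We show that $\mathcal R$ is finitely generated, and flat over $\kappa[\tau_1,\dots,\tau_l]$ along $\tau=0$. For this we may assume $\kappa$ algebraically closed.

Extend $\nu_j$ monomially, with value $1$ on $\tau_j$ and $0$ on the other variables. We get an lc place $\mathcal E_j$ of $(V\times\A^l,\Delta+\sum\dv\tau_j)$. Let $(\mathcal Y,\Delta_{\mathcal Y})$ be a $\Q$-factorial dlt modification extracting all $\mathcal E_j$. Since $K_{\mathcal Y}+\Delta_{\mathcal Y}$ is relatively trivial, $(\mathcal Y,\Delta_{\mathcal Y}-\sum\mathcal E_j)$ has a good minimal model over $V\times\A^l$ (\cite[Theorem 1.1]{Bi}, \cite[Theorem 1.6]{HX}). So $\bigoplus_mH^0(\mathcal Y,-m\sum\mathcal E_j)$ is finitely generated. Its homogeneous localization at $\tau_1\cdots\tau_l$ is $\mathcal R$. The pair $(\operatorname{Spec}\mathcal R,\Delta+\sum\dv\tau_j)$ is crepant over $V\times\A^l$, hence lc. This implies flatness by \cite[Theorem 4.54]{Ko23}.

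Choose generators $y_p\tau^{-\nu(y_p)}$ of $\mathcal R$ over $\kappa[\tau]$ with $y_p\in\fm$. This gives (1). Let $\Gamma$ index the standard monomials of $\mathcal R/(\tau)=\kappa[y]/I$ for a term order. By flatness they form a basis of $\mathcal R/(\tau)^N$ over $\kappa[\tau]/(\tau)^N$. In degree zero this says that the $y^\gamma$ with $\sum_j\nu_j(y^\gamma)<N$ form a basis of $\cA/\mathfrak b_N$, where $\mathfrak b_N=\sum_{a\ge0,|a|=N}\fa_a$. This proves (2).

Lift a Gr\"obner basis of $I$ to relations in $\cA$. Each relation rewrites a monomial as a combination of monomials that either have larger multidegree, or have the same multidegree and are smaller in the term order. There is a linear function of the exponent which increases by at least one under each of these finitely many rules. So $y^\gamma$ is reached in $O(|\gamma|)$ steps, which proves (3).
\end{proof}

\section{Proof of the main theorems}
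\subsection{Specialization of filtrations and CM minimization}\label{s31}
Let $(X,\Delta,L)\to C$ be a locally stable polarized family over a small affine neighborhood of a point $0$ of a smooth curve, with $X$ normal. On $X$ we use $A=A_{(X,\Delta+X_0)}$. Put $L_\eta=L+\eta(K_X+\Delta)$ for small rational $\eta\ge0$.

Fix finitely many valuations $v_i$ on $X$ and numbers $t_i$. The vector $t+\eta A$ defines a filtration of $H^0(X,mL_\eta)$. Let $\F^\eta_0$ be its image on $X_0$, as in \cite[\S5]{BX} and \cite[Theorem 3.5]{H}. We assume that $\F^\eta_0$ is linearly bounded, uniformly in $\eta$; this is clear in both applications below. Let $\F_j^\eta$ be the image on the $j$-th component of $X_0$, whose normalization is $X_j$. By \cite[Lemma 2.12]{H} and its proof, the functions $f$ and the barycenters of $\F_0^\eta$ are the averages of those of the $\F_j^\eta$, with weights $w_j(\eta)=L_\eta^n\cdot X_j/L_\eta^n\cdot X_0$. We omit $\eta$ when it is zero.

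The iteration in the next proof is an algebraic form of the one of Berndtsson and P\u aun \cite{BP}.

\begin{lem}\label{ext}
Let $\varphi$ be an FS function on $(X,L)$ with $\varphi(v_i)\le t_i$, and let $\eta>0$. Then $S(\F_j^\eta)\ge S_{L_\eta|_{X_j}}(\varphi+\eta A)$, where the right side is computed on $(X_j,\Delta_j)$.
\end{lem}
\begin{proof}
Let $\lambda\in\Q$ and $p=m\eta>1$. Suppose that $0\neq s_0\in H^0(X_j,mL_\eta)$ extends to a section $s$ on $X$, vanishes on the non-klt locus of $(X_j,\Delta_j)$, and satisfies
\begin{equation}\label{s0}
v(s_0)/m+\eta A(v)+\varphi(v)>\lambda\quad\text{for all }v\text{ on }X_j.
\end{equation}
Let $\lambda(s)$ be the infimum of $v(s)/m+\eta A(v)+\varphi(v)$ over all $v$ on $X$. It is finite since $\varphi$ is bounded and $A\ge0$.

Let $\fa$ be the flag ideal of $\varphi$ and $m_1$ its level. Take an equivariant log resolution $W\to X\times\A^1$ of all these data, and let $W_j$ be the strict transform of $X_j\times\A^1$. Define $\Theta$ by requiring $K_W+\Theta$ to be the pullback of
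\[
K_{X\times\A^1}+\Delta+X_0+(1+\lambda/\eta)\dv\tau+(1-1/p)\dv s+(\eta m_1)^{-1}\dv\fa .
\]
Then $W_j$ has coefficient one in $\Theta$, and $mL_\eta-K_W-\Theta$ is nef and big over $C\times\A^1$. The assumptions on $s_0$ say that it is a section of $mL_\eta-\lfloor\Theta-W_j\rfloor$ on $W_j$. By Kawamata--Viehweg vanishing it extends to an invariant section $s'$ on $W$. So $s'\in H^0(X,mL_\eta)$, and
\[
v(s')+A(v)+\varphi(v)/\eta\ge(1-1/p)v(s)+\lambda/\eta\quad\text{for all }v\text{ on }X.
\]
It follows that $\lambda(s')\ge(1-1/p)\lambda(s)+\lambda/p$. By iteration, $s_0$ has weight at least $m\lambda$ for $\F_j^\eta$.

Finally, take any section of large degree and of normalized weight at least $\lambda'>\lambda$ for $\varphi+\eta A$. Multiply it by a fixed section lying in the conductor of $X_j\to X_0$ and vanishing on the non-klt locus. The product satisfies the assumptions on $s_0$. Comparing volumes gives the lemma.
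\end{proof}

\begin{prop}\label{spec}
If $(X_0,\Delta_0,L_0)$ is divisorially semistable with threshold $\sigma$, then
\[
S(\F_0^\eta)\ge S(\F_0)+2^{-n}\sigma\eta\sum_jw_jJ(\F_j)-o(\eta).
\]
\end{prop}
\begin{proof}
On $X_j$, \eqref{holder} gives $\|\mu\|_{L_\eta}+\eta\int A\,d\mu\ge(1+\sigma\eta-o(\eta))\|\mu\|_L$. By \eqref{leg} and Lemma \ref{def}(2),
\[
S_{L_\eta}(\varphi+\eta A)\ge S_L(\varphi)+2^{-n}\sigma\eta J_L(\varphi)-o(\eta),
\]
uniformly for FS functions $\varphi$ with a common bound. The approximations \eqref{approx} of $\F_j$ lift to FS functions on $X$ with $\varphi(v_i)\le t_i$. So Lemma \ref{ext} gives $S(\F_j^\eta)\ge S(\F_j)+2^{-n}\sigma\eta J(\F_j)-o(\eta)$. Since the slopes are equal, $w_j(\eta)=w_j+O(\eta^2)$, and we may sum over $j$.
\end{proof}

\begin{cor}\label{gen}
In a locally stable polarized family over a smooth curve, if one fiber is divisorially stable, then so is the geometric generic fiber.
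\end{cor}
\begin{proof}
After a finite base change and normalization we may treat one component at a time; all components have the same slope. Let $\mu=\mu_\xi$ be a measure on the geometric generic fiber. After another base change, the $v_i$ are defined on the generic fiber. Choose $t$ attaining the supremum in \eqref{leg}, normalized by $e(\F_t)=0$. The $v_i$ are horizontal, so the filtrations consist of saturated submodules. Hence $\F^\eta_0$ has the same function $f$ as $\F_{t+\eta A}$.

Let $\varepsilon>\sum w_jJ(\F_j)$ and $w=\min w_j$. On $[e(\F_j)-2\varepsilon/w,e(\F_j)]$ the function $f$ drops by at least $w/2$, so $f^{1/n}$ drops by at least $w/2n$. By concavity, $-e(\F_j)\le4n\varepsilon/w^2$. Therefore $J_L(t)\le(1+4n/w^2)\sum w_jJ(\F_j)$.

Now \eqref{leg} and Proposition \ref{spec} give $\beta(\mu)\ge cJ_L(t)$, with $c>0$ depending only on $X_0$. Comparing $t$ with $2t$ in \eqref{leg}, we get
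\[
\|\mu\|_L\le-\xi\cdot t\le-S_L(2t)\le D_L(-2t)\le2^{n+1}J_L(t).\qedhere
\]
\end{proof}

For a normal polarized family over a projective curve $C$, the CM degree is
\[
\CM(X,\Delta,L)=\frac1{L_0^n}\Bigl((K_{X/C}+\Delta)\cdot L^n-\frac{n}{n+1}\frac{(K_{X_0}+\Delta_0)\cdot L_0^{n-1}}{L_0^n}L^{n+1}\Bigr).
\]

\begin{thm}\label{cm}
Let $(X,\Delta,L)$ and $(X',\Delta',L')$ be normal polarized families with horizontal boundaries over a smooth projective curve $C$, isomorphic over $C\setminus0$. Suppose that $(X,\Delta)$ is locally stable near $0$ and that $(X_0,\Delta_0,L_0)$ is divisorially semistable. Then
\[
\CM(X',\Delta',L')\ge\CM(X,\Delta,L).
\]
If the fiber is divisorially stable, equality holds only if the isomorphism extends over $C$.
\end{thm}
\begin{proof}
Take a common resolution $W$ and write $W_0=\sum b_iE_i$ and $L'=L+G$ with $G=\sum b_it_iE_i$. Put $v_i=b_i^{-1}\ord_{E_i}$ and $P=\sum A(\ord_{E_i})E_i$. Extend the pullback of $K_{X/C}+\Delta$ from a neighborhood of $W_0$ to $W$, so that $L_\eta$ is defined on $W$.

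The weights of $\F_0^\eta$, rounded down, are the elementary divisors at $0$ between the direct images of $m(L_\eta+G+\eta P)$ and $mL_\eta$ (cf.\ \cite[Claim 2]{H}). After adding a large multiple of a fiber to $L$, both direct images are generically generated, and $L,L'$ are nef and big. Hence
\[
S(\F_0^\eta)=\frac{\vol(L_\eta+G+\eta P)-\vol(L_\eta)}{(n+1)L_\eta^n\cdot X_0}.
\]
The volume is differentiable \cite{BFJ}, and the derivative of this expression at $\eta=0$ is
\[
\CM(X',\Delta',L')-\CM(X,\Delta,L)+(X'_{0,\mathrm{red}}-X'_0)\cdot L'^n/L_0^n .
\]
By Proposition \ref{spec}, the difference of the CM degrees is at least $2^{-n}\sigma\sum w_jJ(\F_j)\ge0$.

Suppose that $\sigma>0$ and that equality holds. Then $J(\F_j)=0$ for all $j$. Let $t_j$ be the value at the strict transform of $X_j$, and normalize $G$ so that $\max_jt_j=0$. Then $G\le0$ by the negativity lemma. Since $L'$ is semiample, $e(\F_j)=0$ whenever $t_j=0$.

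If some $t_{j'}$ is negative, we can choose it so that $X_{j'}$ meets a component $X_j$ with $t_j=0$ at a point $x$. For $t_{j'}<\lambda<0$, sections of weight at least $m\lambda$ vanish to order at least $m(\lambda-t_{j'})$ along $X_{j'}$. By Izumi's theorem they vanish to order at least $cm$ at $x$ for some $c>0$. This gives $J(\F_j)>0$, a contradiction.

So all $t_j$ vanish. Then $S(\F_0)=0$, that is, $L'^{n+1}=L^{n+1}$. On the normalized graph of $X\dashrightarrow X'$, the class $L+rG$ is relatively ample for $0<r<1$. Hence $G\cdot(L+rG)^n<0$ unless $G=0$. Therefore $L'=L$ on $W$, and the two ample models coincide.
\end{proof}

\subsection{Separation of scales}\label{s32}
Until the end of \S\ref{s33} we fix a projective lc pair $(X,\Delta)$, two polarizations $L,L'$ and a number $\eta>0$.

\begin{de}
Let $0<\varepsilon\le1$. An \emph{$\varepsilon$-datum} is a finite family $(v_i,a_i,b_i)$ such that
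\[
0<b_i\le a_i-\eta A(v_i)-\varepsilon,\qquad a_i\le1,\qquad D_{L'}(b)>(1+\varepsilon)D_L(a).
\]
In particular $A(v_i)\le1/\eta$.
\end{de}

\begin{lem}\label{depth}
For $\delta>0$ there is $\varepsilon=\varepsilon(n,\delta)>0$ such that, if $D_{L'}(a^0-\eta A)>(1+\delta)D_L(a^0)$ for some $(v_i,a_i^0)$, then an $\varepsilon$-datum exists.
\end{lem}
\begin{proof}
Put $b=a^0-\eta A$ and discard the indices with $b_i\le0$. For small $r>0$ let $a=(1+r)a^0$ and $a'=(1+2r)a^0$. For a large integer $p$ let $I_j=\{i\mid2^{j-p}<a_i^0\le2^j\}$. Then
\[
D_L(a|_{I_j})\le\frac1{L^n}\int_{r2^{j-p}}^{2^{j+1}}c_L(a'-\lambda)\,d\lambda .
\]
Each $\lambda$ lies in at most $p+2+\log_2(1/r)$ of these intervals. So for some residue class of $j$ modulo $p$, the sum of the left sides is at most
\[
\bigl(1+p^{-1}(2+\log_2(1/r))\bigr)(1+2r)^{n+1}D_L(a^0).
\]
The sets $I_j$ in this class partition the index set. By subadditivity, one of them satisfies $D_{L'}(b|_{I_j})>(1+\delta/2)D_L(a|_{I_j})$, if $r$ is small and $p$ is large. Multiply its $v_i,a_i,b_i$ by $2^{-j-1}$.
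\end{proof}

\begin{lem}\label{band}
Let $I\subset\cO_X$ be a nonzero ideal. Every $\varepsilon$-datum yields an $\varepsilon/2$-datum, on a subset of its valuations, for which the ratios of the numbers $\max(1,v_i(I))$ are bounded by a constant independent of the datum.
\end{lem}
\begin{proof}
Let $I\otimes m_1L$ be globally generated, and choose a section $g$ of it with $v_i(g)=v_i(I)$ for all $i$. For a large integer $q$, consider the bands $B_j=\{i\mid q^j\le\max(1,v_i(I))<q^{j+1}\}$. Let $G_1,G_2,\dots$ be increasing unions of consecutive bands, with at least one band omitted between any two of them. We claim that, for every vector $a\le1$,
\begin{equation}\label{super}
\sum_jc_L\bigl((a-1/q)|_{G_j}\bigr)\le(1-m_1/q)^{-n}c_L(a).
\end{equation}
Indeed, for each $j$ there is $r\ge q$ with $v_i(I)\ge r$ on the later groups and $v_i(I)\le r/q$ on $G_j$. The multiples of $g^{m/r}$ in $H^0(mL)$ satisfy the conditions of all later groups. On these multiples, $G_j$ imposes asymptotically at least $c_{(1-m_1/r)L}((a-1/q)|_{G_j})$ conditions. Summing over $j$ proves \eqref{super}.

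Let $q\ge2/\varepsilon$. By Lemma \ref{def}(1), $D_{L'}\le C_0D_L$ for a constant $C_0$. Applying \eqref{super} to the even and to the odd bands gives $\sum_jD_{L'}(b|_{B_j})\le4C_0D_L(a)$ for large $q$. Given $p$, we can therefore discard one residue class of bands modulo $p$ and lose at most $4C_0D_L(a)/p$ from $D_{L'}(b)$. Apply \eqref{super} to the remaining groups. If $p$ and $q$ are large, one group with the numbers $(a_i-1/q,b_i)$ is an $\varepsilon/2$-datum. Its ratios are at most $q^p$.
\end{proof}

\subsection{Rescaling along an lc center}\label{s33}
Fix a log resolution $\pi\colon Y\to X$, write $K_Y+\Delta_Y=\pi^*(K_X+\Delta)$, and let $E=\sum E_j$ be the part of $\Delta_Y$ of coefficient one. The other coefficients are less than one, so
\begin{equation}\label{AY}
A_{(Y,E)}(v)=O(A(v)),\qquad A_Y(v)=A_{(Y,E)}(v)+v(E).
\end{equation}

Choose $H$ very ample on $Y$, an effective divisor $G\sim m_0\pi^*L-K_Y-(n+2)H$, and $0\ne g_0\in H^0(X,m_0L)$ vanishing on $G$. Let $0\ne W\subset H^0(m'L)$, let $p\ge1$ be an integer, and let $\mathcal J=\mathcal J(Y,\frac1p|W|)$. By global generation and subadditivity of multiplier ideals \cite[Chapter 9]{Laz}, $\mathcal J(-G)\otimes(m+m_0)\pi^*L$ is globally generated for $m\ge m'/p$, and
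\begin{equation}\label{mult}
v(W)/p-A_Y(v)\le v(\mathcal J)\le v(W)/p .
\end{equation}
The second inequality holds for all real valuations. We make the same choices for $L'$.

Our goal is the following.

\begin{prop}\label{rescale}
Let $Z$ be an lc center, $\varepsilon>0$ and $C_0\ge1$. There is an integer $\Lambda$ with the following property. Let $\rho\ge1$ and $R\ge R':=\Lambda^{n+2}\rho$ be rational, and let $(v_i,a_i,b_i)$ be an $\varepsilon$-datum with
\[
v_i(E)\le R,\qquad v_i(I_Z)\ge R/C_0,\qquad v_i(I_{Z'})\le\rho\ \text{ for all lc centers }Z'\subsetneq Z.
\]
Then there is an $\varepsilon/2$-datum $(v_i',a_i',b_i')$ with $v_i'(E)\le2R'$ and $v_i'(I_{Z'})=v_i(I_{Z'})$ for all such $Z'$.
\end{prop}

In the proof, an object is called \emph{fixed} if it is independent of the datum and of $\rho,R,\Lambda$. We use only finitely many fixed objects. The constants in $O(\cdot)$ depend only on them, and $\Lambda$ is chosen last. Henselizations are tacitly replaced by fixed \'etale neighborhoods containing the elements we need.

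\subsubsection{Valuations near a stratum}
Let $S$ be a component of $\bigcap_{j\in J}E_j$. Let $x_j$ be equations of the $E_j$ in $\cO_{Y,S}$, and let $z_l\in\cO_{Y,S}$ restrict to a transcendence basis of $\C(S)$. The henselization $\cO^h$ of $\cO_{Y,S}$ contains a unique copy of $\C(S)$ containing the $z_l$. It is also the henselization of $\C(S)[x]$ at the origin.

A valuation $v$ with $A(v)\le1/\eta$ is \emph{$\rho$-close} to $S$ if its center lies in $S$, if $v(E_j)\ge\Lambda\rho/2$ for $j\in J$, and if $v(E_j)\le\rho$ for $j\notin J$. We write $u=u(v)$ both for the vector $(v(x_j))_{j\in J}$ and for the monomial valuation with these weights. Let $\mathcal H_v$ be the completion of $\C(X)$ at $v$.

\begin{lem}\label{close}
If $v$ is $\rho$-close to $S$, there is a distinguished embedding $\cO^h\to\mathcal H_v$. Let $\cO'$ be a fixed local finite \'etale extension of $\cO^h$, embedded in $\overline{\mathcal H}_v$ over $\cO^h$ in any way. Then:
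\begin{enumerate}
\item $v(f)=u(f)+O(\rho)$ for each fixed nonzero $f\in\cO'$;
\item $v(\partial g)\ge v(g)-O(\rho)$ for all $g\in\overline{\mathcal H}_v$, where $\partial$ is $x_j\partial/\partial x_j$ or $\partial/\partial z_l$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $F$ be the divisor defining $v$. The determinant of the map $\Omega_Y(\log E)\to\Omega(\log F)$ has value $A_{(Y,E)}(v)$. So a regular logarithmic vector field of $(Y,E)$ lowers $v$ by at most $A_{(Y,E)}(v)=O(1)$. This persists on finite extensions of $\mathcal H_v$, as they are tame.

Let $f$ be a fixed function on a fixed affine chart containing the center of $v$. Its logarithmic derivatives of bounded order generate an ideal stable under all logarithmic vector fields. Such an ideal is locally monomial in $E$. So $v(f)$ differs by $O(1)$ from the value of a fixed monomial ideal. This gives (1) on $\cO_{Y,S}$, and also $v(x_j)=v(E_j)+O(\rho)$.

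The \'etale neighborhood is a localization of $\cO_{Y,S}[\theta]$, where $\theta$ is a root of a fixed monic polynomial $P$ with $P(0)\in(x)$ and $P'(0)$ a unit. For large $\Lambda$, Hensel's lemma gives a unique root in $\mathcal H_v$ of value at least $\Lambda\rho/2-O(\rho)$. This defines the embedding. Fixed elements of $\cO^h$ have value at least $-O(\rho)$, and so do those of $\cO'$, by integrality. Now (2) follows from the first paragraph, and the argument with derivatives proves (1) on $\cO'$.
\end{proof}

\begin{lem}\label{change}
Let $v$ be $\rho$-close to $S$, and let $u_j'\ge\Lambda\rho$ be rational. There is a valuation $v'$, $\rho$-close to $S$, such that $u(v')=u'$, $v'|_{\C(S)}=v|_{\C(S)}$ and $A(v')\le A(v)$. Moreover $v'(I)=v(I)$ for each fixed ideal $I\subset\cO_Y$ not vanishing on $S$.
\end{lem}
\begin{proof}
Extend $v|_{\C(S)}$ monomially to $\C(S)(x)$ with weights $u'$. Extend it to $\cO^h$ by Hensel's lemma, and restrict to $\C(X)$. The result $v'$ is divisorial. On a fixed unit of $\cO^h$, both $v$ and $v'$ equal the value of its residue in $\C(S)$, which is $O(\rho)$. On a fixed non-unit both are much larger. This gives the assertion on ideals, and the conditions on $v'(E_j)$.

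For $\omega=\bigwedge dz_l\wedge\bigwedge d\log x_j$, let $A_\omega$ be the log discrepancy of $(Y,-\dv\omega)$. Then $A(v)=A_\omega(v)-v(\dv\omega+\Delta_Y)$. The last divisor does not contain $S$, so it has the same value at $v$ and $v'$. The forms $d\log x_j$ have at most logarithmic poles on every model. Hence $A_\omega(v)\ge A_{dz}(v|_{\C(z)})$, and equality holds for the monomial extension $v'$. Thus $A(v')\le A(v)$.
\end{proof}

\subsubsection{Expansion of sections along $Z$}
Put $d=\dim Z$, $k=n-d$ and $\kappa=\C(Z)$. Choose $z_1,\dots,z_d\in\cO_{X,Z}$ restricting to a transcendence basis of $\kappa$. Use them as the first coordinates $z_l$ for every stratum $S$ with $\pi(S)=Z$. Then $\kappa\subset\cO^h_{X,Z}$, compatibly with $\C(S)\subset\cO^h$.

Fix a finite Galois extension $\kappa'/\kappa$ over which the generic fibers of all these $S\to Z$ split into geometrically irreducible components. Let $\widetilde Z$ be the normalization of $Z$ in $\kappa'$. Let $V=\operatorname{Spec}\cA$ be an affine $\kappa'$-variety with a rational point $o$, with ideal $\fm$, whose henselization is $\cO^h_{X,Z}\otimes_\kappa\kappa'$. It has dimension $k$ and is lc with the pullback of $\Delta$.

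We say that $v$ has \emph{scale $R$} if, for some $1\le\rho\le R/\Lambda^2$, it is $\rho$-close to a stratum $S$ with $\pi(S)=Z$, and if $v(E)\le2R$ and $v(I_Z)\ge R/2C_0$. Each $\kappa$-embedding $\kappa'\to\overline{\mathcal H}_v$ extends $v$ to $\kappa'(V)$. We call this extension a \emph{branch}. A branch determines a valuation $w=v|_{\kappa'}$ on $\widetilde Z$. It also determines a component of $S\otimes_\kappa\kappa'$, along which $u$ is an lc place of $V$ centered at $o$.

Put $\epsilon=\varepsilon/100$. We make four choices, in this order.

(a) Choose $C_1\ge1$ such that $A_Y(v)\le C_1R$, $u(g_0)\le C_1R$ and $u(\fm)\ge2R/C_1$ for all $v$ of scale $R$. Put $M=C_1R/\epsilon$.

(b) Choose a valuation ideal $\fa\subset\fm^{\lceil2C_1^2/\epsilon\rceil}$ of some lc place centered at $o$. Choose $h_\alpha\in\cA$ giving a basis of $\cA/\fa$ which diagonalizes the filtrations induced by all lc places centered at $o$. For finitely many places such a basis exists by Proposition \ref{rees}. The bases diagonalizing a given filtration form a closed subset of the variety of bases, so the general case follows by noetherianity.

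(c) For a large integer $q$, call $\nu\in\frac1q\Z_{\ge0}^J$ a \emph{rounding} of $v$ if $R\nu_j\le u_j\le R(\nu_j+2/q)$ for all $j$. Regard $\nu$ as a monomial valuation on each branch. Choose $q$ so large that always
\[
\nu(\fm)\ge1/C_1,\qquad u(h_\alpha)\le R\nu(h_\alpha)+R .
\]
There are only finitely many roundings, and they form a Galois stable set.

(d) Apply Proposition \ref{rees} to the places $q\nu$, and obtain $y$ and $\Gamma$.

We discuss $L$; everything applies equally to $L'$. To simplify notation, assume that $H^0(L)$ generates the section ring. Fix a basis $s_0,s_1,\dots$ of it with $s_0|_Z\ne0$. Write $s_l/s_0=\bar s_l+\zeta_l$ with $\bar s_l\in\kappa$ and $\zeta_l\in\fm$, shrinking $V$ if necessary. For $g\in H^0(X,mL)$, the Taylor coefficients of $g/s_0^m$ in $\zeta$, multiplied by $s_0^m$, are sections of $mL|_Z$. By Proposition \ref{rees} we obtain an expansion
\[
g=\sum_{\gamma\in\Gamma}c_\gamma(g)y^\gamma .
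\]
Here $c_\gamma(g)$ is a rational section of $mL$ on $\widetilde Z$, with poles of order $O(|\gamma|)$ along a fixed divisor. So $w(c_\gamma)\ge-O(\rho|\gamma|)$. The normalizations of $v$ and $w$ on sections agree, since $v(s_0)=w(s_0|_Z)$. Put
\[
\hat v(g)=\min_\gamma\bigl(w(c_\gamma(g))+R\nu(y^\gamma)\bigr).
\]
There is $N=O(m/R)$ such that all terms with $|\gamma|>N$ exceed $2m$. For large $\Lambda$, errors of size $O(\rho N)$ are much smaller than $\epsilon m$.

\begin{lem}\label{compare}
Fix a branch and a rounding of a valuation $v$ of scale $R$. For large $m$ and all $g\in H^0(X,mL)$,
\[
v(g)\ge\min(\hat v(g),2m)-\epsilon m,\qquad\hat v(g)\ge\min(v(g),m)-6\epsilon m .
\]
\end{lem}
\begin{proof}
Lemma \ref{close} gives $v(y^\gamma)\ge R\nu(y^\gamma)-O(\rho|\gamma|)$. Together with the finite identities of Proposition \ref{rees}(3), this proves the first inequality. We prove the second in three steps.

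\emph{Step 1. A polydisc in the fiber.} Let $\Omega$ be a complete, algebraically closed, nontrivially valued extension of $(\kappa',w)$. Take $\tau\in\Omega$ of value $R/q$, and put $\tilde f=\tau^{-q\nu(f)}f$ for $f\in\cA$. The domain $\operatorname{gr}_\nu\cA$ is generated by the initial forms of the $y_l$. Choose linear forms $\ell_1,\dots,\ell_k$ in $\tilde y$, with coefficients in $\C$, which give a Noether normalization of it. Then there are fixed relations over $\kappa'$
\[
P_l(\tilde y_l,\ell)=\tau Q_l(\tilde y,\tau),\qquad \tilde g_0\,Q(\tilde y)=P(\ell)+\tau Q'(\tilde y,\tau),
\]
with $P_l$ monic in $\tilde y_l$ and $P\ne0$.

Consider the affinoid domain $\mathcal B=\{\val\tilde y_l\ge-C_2\rho,\ \val\ell_j\ge0\}$ in $V_\Omega^{\rm an}$. Take $C_2$ large, and then $\Lambda$ large. The first relations force $\val\tilde y_l>-C_2\rho$ on $\mathcal B$. So the map $\ell$ from $\mathcal B$ to the unit polydisc has no boundary, and it is finite \cite[Corollary 2.5.13]{Be}. Hence every Shilov point $v_*$ of $\mathcal B$ lies over the Gauss point. It is a real valuation of $\kappa'(V)$ extending $w$, and
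\begin{equation}\label{shilov}
v_*(f)\ge R\nu(f)-O(\rho)\ \text{ for fixed }f\in\cA,\qquad v_*(g_0)\le C_1R+O(\rho).
\end{equation}
The first bound follows from Proposition \ref{rees}(1), and the second from the last relation.

\emph{Step 2. If a section $f$ of any degree satisfies $v(f)\ge M-C_1R$, then $v_*(f)\ge M-2C_1R-O(\rho)$.} By Taylor expansion, $f=\sum c_\alpha h_\alpha+f'$ with $w(c_\alpha)\ge-O(\rho)$. The remainder $f'$ has value at least $M$ at both $v$ and $v_*$, because $R\nu(\fa)\ge2M$. The same is true of the terms with $u(h_\alpha)\ge2M$. So we may replace $f$ by the sum of the other terms, say $h_1,\dots,h_r$.

By (b), the $u$-initial forms of $h_1,\dots,h_r$ are linearly independent over $\kappa'$. The derivations $x_j\partial/\partial x_j$ and $\partial/\partial z_l$ $(l>d)$ act on the fraction field of the graded ring of $u$ along the stratum. Their field of constants is $\kappa'$, by geometric irreducibility. So there are monomials $\partial_1,\dots,\partial_r$ of order less than $r$ in these derivations such that the Wronskian $\mathcal W=\det(\partial_lh_\alpha)$ satisfies $u(\mathcal W)=\sum u(h_\alpha)$. There are only finitely many possible $\mathcal W$, so Lemma \ref{close} applies to them. Cramer's rule now gives
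\[
w(c_\alpha)+u(h_\alpha)\ge v(f)-O(\rho)\qquad(1\le\alpha\le r).
\]
By (c) and \eqref{shilov}, $v_*(c_\alpha h_\alpha)\ge v(f)-R-O(\rho)$, as required.

\emph{Step 3. Conclusion.} Write $\min(v(g),m)=am$. We may assume $a>\epsilon$. Put $p=\lfloor am/M\rfloor$ and apply \eqref{mult} to $W=\C g$. We find a section $f$ with $v(f)\ge M-C_1R$ and $v_*(f)\le v_*(g)/p+v_*(g_0)$. By Step 2 and \eqref{shilov},
\[
v_*(g)\ge p(M-4C_1R)\ge(a-5\epsilon)m .
\]
By the maximum principle this bound holds on $\mathcal B$, hence on $\mathcal B_0=\{\val\tilde y_l\ge0\}$. The affinoid algebra of $\mathcal B_0$ is reduced, so its supremum norm is equivalent to the quotient norm from $\Omega\langle\tilde y\rangle$ \cite[6.2.4]{BGR}. The constant here depends on $v$ but not on $g$ or $m$. Therefore $g=\sum d_\beta y^\beta$ with $\val d_\beta+R\nu(y^\beta)\ge(a-5\epsilon)m-o(m)$. Rewriting by Proposition \ref{rees}(3) loses $O(\rho N)$ on the terms with $|\gamma|\le N$. This proves the second inequality.
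\end{proof}

\subsubsection{Counting conditions}
The set $\Gamma$ is a finite disjoint union of translates of coordinate orthants of dimension at most $k$. Let $\Gamma_{\mathbb R}$ be the disjoint union of the real orthants corresponding to those of dimension $k$, with Lebesgue measure.

Let finitely many $v_i$ have scale $R$, and fix roundings of them. Let $\iota$ run over their branches, with invariants $(w_\iota,\nu_\iota)$. Put $a_\iota=a_i$ for a branch of $v_i$, and define
\[
\Phi_L(a)=\frac{n!}{d!\,[\kappa':\kappa]}\int_{\Gamma_{\mathbb R}}c_{L|_{\widetilde Z}}\bigl((w_\iota),(a_\iota-\nu_\iota(y^\gamma))\bigr)\,d\gamma .
\]
The integrand is monotone and has bounded support. It depends only on the invariants $(w_\iota,\nu_\iota)$, and not on $R$.

\begin{lem}\label{count}
For every vector $a\le1$,
\[
(1-\epsilon)\Phi_L(a-8\epsilon)\le R^kc_L(v,a)\le(1+\epsilon)\Phi_L(a+8\epsilon).
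\]
\end{lem}
\begin{proof}
Let $F_m\subset H^0(X,mL)$ be the subspace defined by $v_i\ge ma_i$. Fix a basis $(\omega_r)$ of $\kappa'/\kappa$, and let $T_m=\bigoplus_rH^0(X,mL)\omega_r$ and $T'_m=\bigoplus_rF_m\omega_r$. Elements of $T_m$ have expansions as above, and the first inequality of Lemma \ref{compare} holds for them by the same proof. For $g=\sum g_r\omega_r$, the minimum of its values on the branches of $v_i$ equals $\min_rv_i(g_r)+O(\rho)$.

Suppose that $w_\iota(c_\gamma(g))+R\nu_\iota(y^\gamma)\ge m(a_\iota+2\epsilon)$ for all $\iota$ and all $|\gamma|\le N$. Then $g\in T'_m$. After clearing the fixed denominators, the $c_\gamma(g)$ are sections of $(m+O(N))L$ on $\widetilde Z$, and their values change by $O(\rho N)$. So the codimension of $T_m'$ is at most the sum over $\gamma$ of the corresponding codimensions on $\widetilde Z$. This is a Riemann sum of mesh $R/m$. Letting $m\to\infty$ and using Lemma \ref{def}(1) gives the upper bound.

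For the lower bound, use the filtration $\mathfrak b_\bullet$ by total weight from the proof of Proposition \ref{rees}. It is Galois invariant, so its graded ring is $\kappa'\otimes_\kappa\operatorname{gr}\cO_{X,Z}$. In the basis $(\omega_r)$, multiplication by the initial form of $y_l$ is thus given by a fixed matrix with entries lifting to $\cO_{X,Z}$. Multiply these matrices and clear denominators. For $|\gamma|\le N$ and $c\in H^0(\widetilde Z,(m-O(N))L)$, we obtain an element of $T_m$ with initial form $h_\gamma cy^\gamma$. Here $h_\gamma\ne0$ is independent of $c$ and is a product of $O(N)$ fixed rational sections on $\widetilde Z$.

For each $\gamma$, choose a complement $U_\gamma$ to the space of those $c$ with $w_\iota(c)\ge m(a_\iota-8\epsilon)-R\nu_\iota(y^\gamma)$ for all $\iota$. Lift $\bigoplus U_\gamma$ linearly to $T_m$. A nonzero element $g$ of the image has a coefficient $h_\gamma c$ with $0\ne c\in U_\gamma$. So $\hat v_\iota(g)<m(a_\iota-7\epsilon)$ for some $\iota$, and $g\notin T'_m$ by the second inequality of Lemma \ref{compare}. Hence the codimension of $T'_m$ is at least $\sum\dim U_\gamma$. This gives the lower bound.
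\end{proof}

\begin{proof}[Proof of Proposition \ref{rescale}]
At most $n$ of the numbers $v_i(E_j)$ are nonzero. So for some $\rho_i\in\{\rho,\Lambda\rho,\dots,\Lambda^n\rho\}$, none of them lies in $(\rho_i,\Lambda\rho_i]$. Then $v_i$ is $\rho_i$-close to a stratum $S_i$, where we allow $S_i=Y$ for the moment. If $\pi(S_i)\not\subset Z$, then $v_i(I_Z)=O(\rho_i)$ by Lemma \ref{close}, which is impossible. If $\pi(S_i)\subsetneq Z$, then $v_i(I_{\pi(S_i)})\ge\Lambda\rho_i>\rho$, which is also impossible. So $\pi(S_i)=Z$ and $v_i$ has scale $R$.

Let $v_i'$ be given by Lemma \ref{change}, with weights $(R'/R)u(v_i)_j+\Lambda\rho_i$. It has scale $R'$, and $v_i'(I_{Z'})=v_i(I_{Z'})$ for $Z'\subsetneq Z$. The vector $\lfloor qu(v_i)/R\rfloor/q$ is a rounding of both $v_i$ and $v_i'$. The invariants of their branches are the same, since they are read from the extensions of $v_i|_{\C(S_i)}=v'_i|_{\C(S_i)}$ to $\C(S_i)\otimes_\kappa\kappa'$. So the two families have the same $\Phi_L$ and $\Phi_{L'}$.

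Put $a'=a-16\epsilon$ and $b'=b+16\epsilon$. Apply Lemma \ref{count} to all translates of these vectors by $-\lambda$, and integrate over $\lambda\ge0$. We get
\[
D_L(v',a')\le\frac{1+\epsilon}{1-\epsilon}\Bigl(\frac R{R'}\Bigr)^kD_L(v,a),\qquad
D_{L'}(v',b')\ge\frac{1-\epsilon}{1+\epsilon}\Bigl(\frac R{R'}\Bigr)^kD_{L'}(v,b).
\]
Since $A(v_i')\le A(v_i)$, the new family is an $\varepsilon/2$-datum.
\end{proof}

\subsection{Proof of Theorem \ref{mt1}}\label{s34}
\begin{thm}\label{bounded}
Let $(X,\Delta)$ be a projective lc pair with polarizations $L,L'$, and let $\eta,\delta>0$. There are $m$ and $c>0$ with the following property. If $D_{L'}(a-\eta A)>(1+\delta)D_L(a)$ for some $(v_i,a_i)$, then there is an FS function $\varphi$ of level $m$, with weights in $[-1,0]$, such that
\begin{equation}\label{viol}
S_{L'}(\varphi+\eta A)<S_L(\varphi)-c .
\end{equation}
In a family of such pairs over a variety, $m$ and $c$ can be chosen uniformly on a dense open set.
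\end{thm}
\begin{proof}
Apply Lemma \ref{depth}, and then Lemma \ref{band} to the ideal of each lc center. We get an $\varepsilon$-datum and numbers $r_Z\ge1$ such that $\max(1,v_i(I_Z))$ is comparable to $r_Z$ for all $i$. All constants here and below are independent of the initial $(v_i,a_i)$.

If $r_Z$ is the largest of these numbers, then $v_i(E)=O(r_Z)$. Let $\rho$ be a suitable constant multiple of $\max\{1,r_{Z'}\mid Z'\subsetneq Z\}$. Either $r_Z=O(\rho)$ already, or Proposition \ref{rescale} applies. In both cases we get a datum with $v_i(E)=O(\rho)$ and with the same values on the $I_{Z'}$. We continue with a center $Z'\subsetneq Z$ of largest $r_{Z'}$. After at most $n$ steps we have an $\varepsilon$-datum, for a new constant $\varepsilon$, with $v_i(E)=O(1)$. By \eqref{AY}, $A_Y(v_i)=O(1)$.

By Izumi's inequality there is a constant $T\ge1$ with $v_i(s)\le Tm$ for all nonzero $s\in H^0(mL)$. Convexity of the Okounkov body gives $c_L(v_i,x)\ge(x/T)^nL^n$ for $0<x\le T$. Since $a_i\ge\varepsilon$, it follows that $D_L(a)\ge c_0$ for a constant $c_0>0$.

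Let $m$ be large. For $\lambda\in\frac1m\Z\cap[0,1]$, consider the linear series $W_\lambda$ defined by $v_i\ge a_i-\lambda$, whenever it is nonzero. Let $\mathcal J_\lambda$ be its asymptotic multiplier ideal on $Y$ at level $m-m_0$. Give weight $-\lambda$ to the sections of $\mathcal J_\lambda(-G)\otimes m\pi^*L$, and weight $-1$ to all sections of $mL$. This defines an FS function $\varphi\le0$.

The first inequality of \eqref{mult} gives $\varphi(v_i)\le-a_i+O(1/m)$. So $S_{L'}(\varphi+\eta A)\le-D_{L'}(b)$ for large $m$. By the second inequality, if $g\in W_\lambda$ has degree $p(m-m_0)$, then $gg_0^p$ has normalized weight at least $-\lambda$ for $\varphi$. So $S_L(\varphi)\ge-D_L(a)-O(1/m)$. This proves \eqref{viol} with $c=\varepsilon c_0/2$.

All constants were determined by finitely many fixed objects. These are a log resolution, \'etale neighborhoods, sections and functions, their Newton polyhedra, polynomial identities among them, and presentations of finitely generated Rees algebras. In a family, choose them on the geometric generic fiber and spread them out. By generic flatness they specialize, with the same properties and the same standard monomials, over a dense open set. This proves the last assertion.
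\end{proof}

Very general fibers of a family over a variety are isomorphic, as abstract polarized pairs, to the geometric generic fiber. So they all have the same threshold $\sigma_{\rm gen}$.

\begin{thm}\label{generic}
Let $(X,\Delta,L)\to B$ be a locally stable family of polarized lc pairs over a variety, and let $s_1<\sigma_{\rm gen}$. Then $\sigma(X_b,\Delta_b,L_b)\ge s_1$ on a dense open subset of $B$.
\end{thm}
\begin{proof}
Choose a rational $s\in(s_1,\sigma_{\rm gen})$, and put $L'=L+\eta(K_{X/B}+\Delta-sL)$. By \eqref{holder}, uniformly on the fibers,
\[
\|\mu\|_{L'}+\eta\int A\,d\mu-\|\mu\|_L=\eta\bigl(\beta(\mu)-s\|\mu\|_L\bigr)+O(\eta^{1+\alpha_n})\|\mu\|_L .
\]
Fix a small rational $\eta>0$. On a very general fiber the left side is nonnegative. So by \eqref{leg}, every FS function on such a fiber satisfies
\begin{equation}\label{good}
S_{L'}(\varphi+\eta A)\ge S_L(\varphi).
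\end{equation}

There is a rational $r\in(0,1]$, independent of $b$, with the following property. If the fiber over $b$ has threshold less than $s_1$, then some $\mu$ satisfies $\|\mu\|_{L'}+\eta\int A\,d\mu<\|\mu\|_{L_1}$, where $L_1=L/(1+r)$. By \eqref{leg}, $S_{L'}(t+\eta A)<S_{L_1}(t)$ for some $t$. Normalize $t$ so that $e(\F_t)=0$ for $L_1$, put $a=-t$, and add the trivial valuation with value $0$. Lemma \ref{def}(2) gives
\[
D_{L'}(a-\eta A)>D_{L_1}(a)\ge(1+2^{-n}r)D_L(a).
\]

Suppose that such points $b$ are dense. By Theorem \ref{bounded}, a dense set of them carries FS functions $\varphi_b$ satisfying \eqref{viol}, with a common level $m$ and a common $c$. The FS functions of level $m$ with weights in $[-1,0]$ are parametrized by finitely many flag bundles over an open subset of $B$. Let $\mathcal P$ be a component of the closure of $\{\varphi_b\}$ which dominates $B$.

At a very general point $\varphi$ of $\mathcal P$, \eqref{good} holds. By \eqref{approx} there is an FS function $\varphi'$ for $L'$ with
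\[
\varphi'\le\varphi+\eta A,\qquad S_{L'}(\varphi')>S_L(\varphi)-c .
\]
These conditions are read from coefficients and intersection numbers on a log resolution of $\Delta$ and the two flag ideals. By spreading out, such a $\varphi'$ exists at every point of a dense open subset of $\mathcal P$. This contradicts \eqref{viol}.
\end{proof}

\begin{thm}\label{open}
In a locally stable polarized family over a reduced scheme $B$ of finite type, the divisorially stable locus $U$ is Zariski open.
\end{thm}
\begin{proof}
It suffices to show that $U$ contains a dense open subset of every closed subvariety that it meets. So let $B$ be irreducible and let $b_0\in U$. Take a smooth curve mapping to $B$ through $b_0$ and through a very general point. By Corollary \ref{gen}, the very general fiber over $B$ is divisorially stable.

After shrinking $B$ and making a finite base change, the normalization of the total space is a disjoint union of locally stable families of lc pairs, and it normalizes every fiber. These families have equal slopes and positive $\sigma_{\rm gen}$. Apply Theorem \ref{generic} to each of them.
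\end{proof}

Finally, let $\mathcal M$ be the stack of locally stable families $X\to S$ with a relatively ample line bundle and divisorially stable fibers. Over nonreduced bases we impose Koll\'ar's condition, and we rigidify by the scalar automorphisms of the line bundle.

\begin{cor}\label{moduli}
$\mathcal M$ is a separated Deligne--Mumford stack locally of finite type, and it has a separated coarse moduli space.
\end{cor}
\begin{proof}
Polarized schemes form an algebraic stack locally of finite type with affine diagonal, and local stability is representable \cite[Chapters 3 and 6]{Ko23}. By Theorem \ref{open}, $\mathcal M$ is algebraic.

Consider two families in $\mathcal M$ over a smooth curve, and an isomorphism between them away from $0$. After a finite base change, normalize both, and compactify the components in the same way at infinity. The special fiber of each component is divisorially stable. Applying Theorem \ref{cm} in both directions, we see that the isomorphism extends to the normalizations. It respects the conductors and their involutions, because these are horizontal. So it descends by \cite[Proposition 5.3]{Ko13}. On each component, the two line bundles differ by a multiple of the special fiber. These multiples agree along the conductor, so the isomorphism respects the polarizations.

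Thus the diagonal of $\mathcal M$ is proper and affine, hence finite. In characteristic zero this makes $\mathcal M$ a separated Deligne--Mumford stack. The coarse space exists by \cite{KM}.
\end{proof}

\end{document}
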